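\documentclass[12pt]{article}
\usepackage{times}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sm}[3]{\left(\begin{smallmatrix} #1 & #2 \\ #2 & #3 \end{smallmatrix}\right)}

\title{Multiplicity of line bundles: \\ undecidability and non-analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
We construct a projective manifold on which no algorithm can decide whether the multiplicity, or volume, of a big line bundle is an integer.

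We also construct a fourfold whose volume function is nowhere of class $\mathscr{C}^4$ on an open subset of the big cone. This disproves the analyticity conjecture of Ein, Lazarsfeld, Musta\c{t}\u{a}, Nakamaye and Popa.

Finally, we observe that the non-pluripolar numerical Kodaira-Iitaka dimension is not invariant under Galois conjugation, and so has no algebraic interpretation.

\tableofcontents

\section{Introduction}\label{sect_intro}

Let $L$ be a holomorphic line bundle on a connected complex projective manifold $X$ of dimension $n$. If some multiple of $L$ has a non-zero section, then along sufficiently divisible $k$ we have
\begin{equation}
	h^0(X, kL) \sim \vol_{\kappa}(L) \cdot \frac{k^{\kappa(L)}}{\kappa(L)!},
\end{equation}
see \cite{KK}. The integer $\kappa(L)$ is the \textit{Kodaira-Iitaka dimension} of $L$, and the positive number $\vol_{\kappa}(L)$ is its \textit{multiplicity}. When $L$ is big, that is, $\kappa(L) = n$, the multiplicity is the \textit{volume} $\vol(L)$.

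Boucksom \cite{Bou} expressed the volume through a positive current $T_{\min} \in c_1(L)$ with minimal singularities and the non-pluripolar product:
\begin{equation}\label{eq_bouck}
	\vol(L) = \int_X T_{\min}^n.
\end{equation}
Finski \cite{Fin} recently obtained analytic formulas of this kind for all graded linear series.

In the classical cases, there is also an algebraic formula. The volume of a nef line bundle is its self-intersection, and on a surface the volume is a rational number read off from the Zariski decomposition. In higher dimensions, volumes can be irrational or transcendental, see \cite{Cut, KLM, BoN}, but these examples are still given by explicit integrals over semi-algebraic sets.

We study how much of this explicit picture survives in general. We do so at three levels: for the value of the multiplicity, for its dependence on $L$, and for numerical versions of $\kappa(L)$.

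Our main result says that multiplicities cannot be determined exactly by any algorithm, even on one fixed manifold. In its statement, a line bundle is given by its integer coordinates with respect to fixed generators of the N\'eron-Severi group.

\begin{thm}\label{thm_undec}
	There is a connected projective manifold $X$, defined over $\overline{\Q}$, such that no algorithm can decide, for a given big line bundle $L$ on $X$, whether $\vol(L)$ is an integer.
\end{thm}

The reason is that multiplicities detect integer solutions of polynomial equations.

\begin{thm}\label{thm_dioph}
	For every $d \in \N$, there is a connected projective manifold $X_d$, defined over $\overline{\Q}$, with the following property. From any $R \in \Z[x_1, \ldots, x_{11}]$ of degree at most $d$, one can compute a big line bundle $L$ on $X_d$ and an integer $c$ such that $\vol(L) \geq c$, and
	\begin{equation}
		\vol(L) = c \quad \Longleftrightarrow \quad R \text{ has no zero in } \Z^{11}.
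	\end{equation}
\end{thm}

\begin{rem}
	a) The manifold $X_d$ is a fiber product of $\PP^1$-bundles over the product of a K3 surface and a power of an elliptic curve.

	b) K\"uronya-Lozovanu-Maclean \cite{KLM} raised the question of whether volumes are periods in the sense of Kontsevich-Zagier. The conjecture \cite[Conjecture 1]{KZ} implies that equality of periods is decidable. If it holds, then by Theorem \ref{thm_dioph} and Theorem \ref{thm_sun} below, no algorithm writes volumes as periods. We do not exhibit an individual volume which is not a period.

	c) Our method does not settle whether the Kodaira-Iitaka dimension itself is computable.
\end{rem}

The proof starts from the construction of Cutkosky \cite{Cut}, in which the volume on a projective bundle is an integral of volumes on the base. We arrange that this integral runs over a curved convex set of classes on a K3 surface. It takes a prescribed rational value exactly when all these classes are nef. The surface has infinitely many effective $(-2)$-classes, indexed by $\Z^{11}$, and the convex set is shaped so that it crosses the wall of such a class exactly when its index is a zero of $R$.

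We next consider the volume as a function on the real N\'eron-Severi space $N^1(X)$. It is of class $\mathscr{C}^1$ on the big cone by \cite{BFJ, LM}, and piecewise polynomial there when $n = 2$ by \cite{BKS}. Ein-Lazarsfeld-Musta\c{t}\u{a}-Nakamaye-Popa \cite[\S 2]{ELMNP} conjectured that it is always real analytic on a dense open subset of the big cone. This is not so.

\begin{thm}\label{thm_rough}
	There are a smooth projective fourfold $X$ and a non-empty open cone $U \subset N^1(X)$ of big classes, such that $\vol$ is not of class $\mathscr{C}^4$ on any non-empty open subset of $U$.
\end{thm}

\begin{rem}
	For incomplete multigraded linear series, the volume function was known to be essentially arbitrary, see \cite{LM, KLM}. For complete linear series, Filip-Lesieutre-Tosatti \cite{FLT} found irregular behavior at the boundary of the big cone, governed by cusp excursions of hyperbolic geodesics. In our example, cusps produce singularities in the interior of the big cone. The volume is given there by an explicit series over Farey intervals, see (\ref{eq_vol_farey}).
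\end{rem}

We finally turn to line bundles which are not big. For a K\"ahler form $\omega$, Finski \cite{Fin} introduced
\begin{equation}
	\kappa_{\rm np}(L) := \max \big\{ i : T_{\min}^i \wedge \omega^{n - i} \neq 0 \big\},
\end{equation}
where the product is again non-pluripolar, and asked for an algebraic interpretation of this invariant. We deduce from a theorem of Koike \cite{Koi} that there is none.

\begin{prop}\label{prop_np}
	There are a smooth projective surface $X$ over $\overline{\Q}$, an effective nef line bundle $L$ on it, and $\sigma \in {\rm Gal}(\overline{\Q}/\Q)$, such that $\kappa_{\rm np}(L) = 1$ and $\kappa_{\rm np}(L^{\sigma}) = 0$.
\end{prop}

The algebraic numerical dimensions of \cite{Nak, Leh} include the growth exponent of $h^0(X, kL + A)$ for ample $A$. Lesieutre \cite{Les} showed that for an irrational $\R$-divisor this exponent need not be an integer. The simplest case of our construction shows the same for line bundles.

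\begin{prop}\label{prop_frac}
	There are a smooth projective threefold $X$ and an effective line bundle $L$ on it, such that for every ample $A$, the sequence $h^0(X, kL + A) / k^{3/2}$ has a finite positive limit.
\end{prop}

Section \ref{sect_blocks} collects the three constructions from which our examples are assembled. Theorems \ref{thm_undec} and \ref{thm_dioph} are proved in Section \ref{sect_dioph}, Theorem \ref{thm_rough} in Section \ref{sect_rough}, and the two propositions in Section \ref{sect_num}.

\textbf{Notation.}
Line bundles are written additively, and $x_+ := \max(x, 0)$. We use the following standard facts, see \cite[\S 2.2, \S 2.3]{Laz} and \cite{BKS}. The volume extends to a continuous function on $N^1(X)$, homogeneous of degree $n$ and positive exactly on the big cone. It does not decrease when a pseudoeffective class is added. On a product, by the K\"unneth formula,
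\begin{equation}\label{eq_product}
	\vol(D_1 \boxtimes D_2) = \binom{n_1 + n_2}{n_1} \vol(D_1) \vol(D_2), \qquad D_i \in N^1(X_i), \quad n_i = \dim X_i.
\end{equation}
If $D = P + N$ is the Zariski decomposition of a pseudoeffective class on a surface, then
\begin{equation}\label{eq_zariski}
	\vol(D) = P^2 = D^2 - N^2.
\end{equation}
In particular, $\vol(D) \geq D^2$ for such $D$, with equality if and only if $D$ is nef.

\section{Volumes: three building blocks}\label{sect_blocks}

In this section, we describe the volume on three kinds of manifolds. The first two are classical.

\textbf{Example 1: fiber products of $\PP^1$-bundles.}
Let $M_1, \ldots, M_r$ be line bundles on a projective manifold $Y$ of dimension $p$. Let $\pi : X \to Y$ be the fiber product of the bundles $\PP(\mathscr{O} \oplus M_i)$, and let $H_i$ be their tautological quotient line bundles. For $M_0 \in N^1(Y)$ and a box $B = \prod_i [\alpha_i, \beta_i] \subset \R^r$, we put
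\begin{equation}
	L(M_0, B) := \pi^* \Big( M_0 + \sum_i \alpha_i M_i \Big) + \sum_i (\beta_i - \alpha_i) H_i.
\end{equation}
The following formula goes back to \cite{Cut}, cf. \cite{ELMNP, KLM}.

\begin{lem}\label{lem_box}
	We have
	\begin{equation}
		\vol(L(M_0, B)) = \frac{(p + r)!}{p!} \int_B \vol \Big( M_0 + \sum_i t_i M_i \Big) dt.
	\end{equation}
\end{lem}
\begin{proof}
	By continuity and homogeneity, we may assume that $M_0$ is a line bundle and $\alpha_i, \beta_i \in \Z$. Then
	\begin{equation}\label{eq_weights}
		h^0(X, k L(M_0, B)) = \sum_{j \in kB \cap \Z^r} h^0 \Big( Y, k M_0 + \sum_i j_i M_i \Big).
	\end{equation}
	Each term is $O(k^p)$. Writing $M_i$ as a difference of very ample divisors and restricting to them, we see that changing one $j_i$ by $1$ changes the term by $O(k^{p - 1})$. So the terms, multiplied by $p! / k^p$, are uniformly bounded and uniformly Lipschitz functions of $t = j / k$. For every rational $t$, they converge to $\vol(M_0 + \sum t_i M_i)$ as $k$ runs through the factorials. Hence the Riemann sums (\ref{eq_weights}), after normalization, converge to the integral.
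\end{proof}

\textbf{Example 2: the square of an elliptic curve.}
We fix an elliptic curve $E$ over $\Q$ without complex multiplication. For a primitive vector $\xi \in \Z^2$, let $C_{\xi} := \{ \xi_1 z_1 + \xi_2 z_2 = 0 \} \subset E^2$. Then $C_{\xi} \cdot C_{\eta} = \det(\xi, \eta)^2$. The N\'eron-Severi group of $E^2$ is identified with the symmetric integer $2 \times 2$ matrices, so that $C_{\xi}$ corresponds to $\xi \xi^T$ and a class $Q$ has self-intersection $2 \det Q$. Both the nef cone and the pseudoeffective cone consist of the positive semi-definite matrices, see \cite[\S 1.5.B]{Laz}. Thus
\begin{equation}\label{eq_abelian}
	\vol(Q) = 2 \det Q \quad \text{if } Q \geq 0, \qquad \vol(Q) = 0 \quad \text{otherwise}.
\end{equation}

\textbf{Example 3: a K3 surface.}
Choose an $11$-dimensional rational subspace of $(E_8 \oplus E_8) \otimes \Q$ containing none of the finitely many roots, and let $\Lambda$ be its intersection with $E_8 \oplus E_8$. This is an even positive definite lattice of rank $11$, with no vector of square $2$.

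The orthogonal sum of the hyperbolic plane and $\Lambda(-1)$ is a primitive sublattice of the K3 lattice, of signature $(1, 12)$. Hence it is the Picard lattice of a projective K3 surface $S$, see \cite[\S 1]{Mor}. By specialization \cite{And, MP}, we can take $S$ to be defined over $\overline{\Q}$.

We write classes on $S$ as $(v, u, t) \in \R \times \Lambda_{\R} \times \R$, with
\begin{equation}
	(v, u, t) \cdot (v', u', t') = v t' + t v' - \langle u, u' \rangle.
\end{equation}
After changing the identification by a sign and an element of the Weyl group, we can assume that $F := (0, 0, 1)$ is nef, see \cite[Chapter 8, \S 2]{Huy}. For $m \in \Lambda_{\R}$ and $\sigma \in \R$, we put
\begin{equation}
	C(m, \sigma) := \big( 1, m, \tfrac{1}{2} |m|^2 - 1 + \sigma \big) = C(m, 0) + \sigma F.
\end{equation}
Then $C(m, \sigma) \cdot F = 1$ and $C(m, \sigma)^2 = 2 \sigma - 2$.

\begin{lem}\label{lem_k3}
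	Let $D \in N^1(S)$ satisfy $D \cdot F > 0$ and $D \cdot C(m, 3/4) \geq 0$ for all $m \in \Lambda_{\R}$. Then $\vol(D) \geq D^2 > 0$, and
	\begin{equation}
		\vol(D) = D^2 \quad \Longleftrightarrow \quad D \cdot C(m, 0) \geq 0 \text{ for all } m \in \Lambda.
	\end{equation}
\end{lem}
\begin{proof}
	Write $D = (v, u, t)$, so that $v = D \cdot F > 0$. We have $D^2 = 2 v \, D \cdot C(u / v, 1) \geq v^2 / 2$. As $D \cdot F > 0$, the class $D$ is big. By (\ref{eq_zariski}), it remains to show that the condition on the right is equivalent to the nefness of $D$.

	For $m \in \Lambda$, the class $C(m, 0)$ is integral, has square $-2$ and is positive on $F$. By the Riemann-Roch theorem, it is effective. So the condition is necessary.

	Assume now that it holds, and let $C = (k, u', t')$ be the class of an irreducible curve. Then $k = C \cdot F \geq 0$ and $C^2 \geq -2$. If $k = 0$, then $|u'|^2 \leq 2$, so $u' = 0$ and $C$ is a positive multiple of $F$. If $k \geq 1$, then $C = k \, C(m, \sigma)$ with $m = u' / k$ and $\sigma \geq 1 - k^{-2}$. Thus either $k = 1$, $m \in \Lambda$ and $\sigma \geq 0$, or else $\sigma \geq 3/4$. As $D \cdot C(m, \sigma)$ increases with $\sigma$, we get $D \cdot C \geq 0$ in all cases.
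\end{proof}

\section{Multiplicities and Diophantine equations}\label{sect_dioph}

In this section, we prove Theorems \ref{thm_undec} and \ref{thm_dioph}. Section \ref{sect_convex} contains two lemmas from convex geometry. In Section \ref{sect_constr}, we build the manifold and attach a polynomial to each class in a certain cone. Section \ref{sect_h10} carries out the reduction from Hilbert's tenth problem.

Enlarging $d$ if necessary, we assume throughout that $d = 2^e$ with $e \geq 1$. We write
\begin{equation}
	s(m) := 1 + \tfrac{1}{2} |m|^2, \qquad m \in \Lambda_{\R}.
\end{equation}

\subsection{Preliminaries from convex geometry}\label{sect_convex}

The first lemma is a form of the identity used by Hilbert \cite{Hil} in his solution of Waring's problem. Let $V$ be the space of real polynomials of degree at most $2d$ on $\Lambda_{\R}$.

\begin{lem}\label{lem_hilbert}
	There are affine functions $\ell_1, \ldots, \ell_J$ on $\Lambda_{\R}$ with rational coefficients, and positive rational numbers $\lambda_j$, such that $\ell_j^2 \leq s$, the powers $\ell_j^{2d}$ span $V$, and $s^d = \sum_j \lambda_j \ell_j^{2d}$.
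\end{lem}
\begin{proof}
	We regard $s$ as the restriction of a Euclidean squared norm on $\R \oplus \Lambda_{\R}$ to $\{1\} \times \Lambda_{\R}$, and affine functions as linear forms. By rotation invariance, the average of $\ell^{2d}$ over all $\ell$ of unit norm is a positive multiple of $s^d$. The powers $\ell^{2d}$ span $V$. So a non-zero linear functional which is non-negative on all of them is positive on $s^d$. Hence $s^d$ is an interior point of the convex cone which they generate.

	By density, $s^d$ is also interior to the cone generated by finitely many $\ell_j^{2d}$ with rational $\ell_j$. We rescale these so that $\ell_j^2 \leq s$. For small rational $\epsilon > 0$, the rational point $s^d - \epsilon \sum \ell_j^{2d}$ lies in this rational polyhedral cone, so it is a non-negative rational combination of the $\ell_j^{2d}$.
\end{proof}

The second lemma uses the standard description of power functions by a chain of quadratic inequalities, cf. \cite{BN}. Consider the box
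\begin{equation}
	B := [0, 1]^{e + 2} \times [-1, 1], \quad \text{with coordinates } z = (a, b, \beta_1, \ldots, \beta_e, y).
\end{equation}
We set $\beta_0 := 1$, and define
\begin{equation}
	Q_i(z) := \begin{pmatrix} b & \beta_i \\ \beta_i & \beta_{i - 1} \end{pmatrix}, \quad i = 1, \ldots, e,
	\qquad
	Q_{e + 1}(z) := \begin{pmatrix} a & y \\ y & \beta_e \end{pmatrix}.
\end{equation}
Let $K \subset B$ be the compact convex set on which all $Q_i(z)$ are positive semi-definite:
\begin{equation}
	K = \big\{ z \in B : \beta_i^2 \leq b \beta_{i - 1} \text{ for } i = 1, \ldots, e, \text{ and } y^2 \leq a \beta_e \big\}.
\end{equation}
Let $K^{\circ}$ be the set where all these inequalities, including those defining $B$, are strict. It contains the point $a = b = 1/2$, $\beta_i = 1/4$, $y = 0$, and so it is dense in $K$ by convexity.

\begin{lem}\label{lem_body}
	a) The integral over $K$ of a polynomial with rational coefficients is a rational number, which can be computed.

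	b) For all real numbers $s \geq 1$ and $\ell$ with $\ell^2 \leq s$, we have
	\begin{equation}\label{eq_min}
		\min_{z \in K} \big( (d - 1) b + d a s - 2 d y \ell \big) = - \frac{\ell^{2d}}{s^d}.
	\end{equation}
\end{lem}
\begin{proof}
	a) We integrate first over $|y| \leq \sqrt{a \beta_e}$, then over $0 \leq \beta_i \leq \sqrt{b \beta_{i - 1}}$ for $i = e, \ldots, 1$, and finally over $a, b \in [0, 1]$. After each step, the result is a rational linear combination of monomials with non-negative rational exponents.

	b) Put $g := \ell^2 / s \in [0, 1]$. On $K$, we have $\beta_e \leq b^{1 - 1/d}$. The inequality between the arithmetic and geometric means gives
	\begin{equation}
		2 y \ell \leq 2 \sqrt{a s \cdot \beta_e g} \leq a s + \beta_e g,
		\qquad
		d \beta_e g \leq d \, b^{1 - 1/d} g \leq (d - 1) b + g^d.
	\end{equation}
	So the minimum is at least $-g^d$. This value is attained at the point of $K$ given by $b = g^d$, $\beta_i = b^{1 - 2^{-i}}$, $a = g^d / s$ and $y = g^{d - 1} \ell / s$.
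\end{proof}

\subsection{From polynomials to line bundles}\label{sect_constr}

We now transport $K$ to $N^1(S)$. Write $\ell_j(m) = t_j + \langle u_j, m \rangle$ with $t_j \in \Q$, $u_j \in \Lambda_{\Q}$, and consider the rational classes $H := (1, 0, 2)$ and $D_j := (0, -u_j, t_j)$. They satisfy
\begin{equation}\label{eq_pairings}
	H \cdot C(m, \sigma) = s(m) + \sigma, \quad D_j \cdot C(m, \sigma) = \ell_j(m), \quad H \cdot F = 1, \quad D_j \cdot F = 0.
\end{equation}
Define rational linear maps $\Phi_j : \R^{e + 3} \to N^1(S)$ by
\begin{equation}
	\Phi_j(z) := (d - 1) b \, F + d a \, H - 2 d y \, D_j.
\end{equation}
For $w = (w_0, \ldots, w_J) \in \R_{>0}^{J + 1}$ and $\mathbf{z} = (z_1, \ldots, z_J) \in B^J$, we put
\begin{equation}
	D_w(\mathbf{z}) := w_0 F + \sum_{j = 1}^J w_j \Phi_j(z_j) \in N^1(S),
	\qquad
	P_w := w_0 s^d - \sum_{j = 1}^J w_j \ell_j^{2d} \in V.
\end{equation}
By (\ref{eq_min}) and (\ref{eq_pairings}), for all $m \in \Lambda_{\R}$ and $\sigma \geq 0$, we have
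\begin{equation}\label{eq_key}
\begin{aligned}
	\min_{\mathbf{z} \in K^J} D_w(\mathbf{z}) \cdot C(m, \sigma)
	& = w_0 - \sum_{j = 1}^J \frac{w_j \ell_j(m)^{2d}}{(s(m) + \sigma)^d} \\
	& = \frac{P_w(m) + w_0 \big( (s(m) + \sigma)^d - s(m)^d \big)}{(s(m) + \sigma)^d}.
\end{aligned}
\end{equation}

To construct the manifold, let
\begin{equation}
	Y := S \times (E^2)^{J(e + 1)},
\end{equation}
with the abelian factors indexed by the pairs $(i, j)$, $1 \leq i \leq e + 1$, $1 \leq j \leq J$. Fix an integer $N \geq 1$ such that all $N \Phi_j$ are integral, and consider the class
\begin{equation}\label{eq_affine}
	N D_w(\mathbf{z}) \boxtimes \big( w_j Q_i(z_j) \big)_{i, j} \in N^1(Y).
\end{equation}
It is an affine function of the $r := J(e + 3)$ coordinates of $(w_1 z_1, \ldots, w_J z_J)$. The linear part of this function is integral and independent of $w$, so it is given by fixed line bundles $M_1, \ldots, M_r$ on $Y$. The constant part $M_0(w)$ comes from $N w_0 F$ and from the entries $w_j \beta_0$. It is an integral linear function of $w$.

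We let $X_d$ be the manifold of Example 1 attached to $Y$ and $M_1, \ldots, M_r$. It is defined over $\overline{\Q}$. We put
\begin{equation}
	L_w := L \big( M_0(w), \, w_1 B \times \cdots \times w_J B \big) \in N^1(X_d).
\end{equation}
This class is linear in $w$, and it is the class of a line bundle when $w$ is integral.

Let $\rho(z) := \prod_i \det Q_i(z)$, a polynomial which is positive on $K^{\circ}$. We apply Lemma \ref{lem_box}, together with (\ref{eq_product}) and (\ref{eq_abelian}). The abelian factors cut the domain of integration down from $B^J$ to $K^J$, and we obtain
\begin{equation}\label{eq_vol_lw}
	\vol(L_w) = \gamma \prod_{j = 1}^J w_j^{3e + 5} \int_{K^J} \vol(D_w(\mathbf{z})) \prod_{j = 1}^J \rho(z_j) \, d\mathbf{z},
\end{equation}
where $\gamma$ is a positive rational constant. We compare this with
\begin{equation}\label{eq_pi}
	\Pi(w) := \gamma \prod_{j = 1}^J w_j^{3e + 5} \int_{K^J} D_w(\mathbf{z})^2 \prod_{j = 1}^J \rho(z_j) \, d\mathbf{z}.
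\end{equation}
By Lemma \ref{lem_body}a), $\Pi$ is a homogeneous polynomial of positive degree with rational coefficients.

\begin{thm}\label{thm_criterion}
	Let $w \in \R_{>0}^{J + 1}$ be such that $P_w \geq - \frac{3}{4} w_0$ on $\Lambda_{\R}$. Then $\vol(L_w) \geq \Pi(w) > 0$, and
	\begin{equation}
		\vol(L_w) = \Pi(w) \quad \Longleftrightarrow \quad P_w(m) \geq 0 \text{ for all } m \in \Lambda.
	\end{equation}
\end{thm}
\begin{proof}
	Since $s \geq 1$, we have $(s + 3/4)^d - s^d \geq 3/4$. By (\ref{eq_key}) and our assumption, it follows that $D_w(\mathbf{z}) \cdot C(m, 3/4) \geq 0$ for all $m \in \Lambda_{\R}$ and $\mathbf{z} \in K^J$. Moreover, $D_w(\mathbf{z}) \cdot F > 0$ on $(K^{\circ})^J$, because $\Phi_j(z) \cdot F = d a$. So Lemma \ref{lem_k3} applies at every point of $(K^{\circ})^J$, and it gives $\vol(L_w) \geq \Pi(w) > 0$.

	The integrands in (\ref{eq_vol_lw}) and (\ref{eq_pi}) are continuous. Hence equality holds if and only if $\vol(D_w(\mathbf{z})) = D_w(\mathbf{z})^2$ on all of $(K^{\circ})^J$. By Lemma \ref{lem_k3} and the density of $K^{\circ}$, this means that $D_w(\mathbf{z}) \cdot C(m, 0) \geq 0$ for all $m \in \Lambda$ and $\mathbf{z} \in K^J$. By (\ref{eq_key}) with $\sigma = 0$, this is the condition that $P_w \geq 0$ on $\Lambda$.
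\end{proof}

\subsection{Reduction from Hilbert's tenth problem}\label{sect_h10}

We fix a basis of $\Lambda$, and identify $\Lambda$ with $\Z^{11}$.

\begin{proof}[Proof of Theorem \ref{thm_dioph}]
	By Lemma \ref{lem_hilbert}, solving a linear system gives $\mu_j \in \Q$ with $1 - R^2 = \sum \mu_j \ell_j^{2d}$. Choose an integer $w_0 \geq 2$ so large that all $w_j := w_0 \lambda_j + \mu_j$ are positive. Then
	\begin{equation}
		P_w = R^2 - 1 \geq - \tfrac{3}{4} w_0.
	\end{equation}
	We multiply $w$ by a positive integer $M$, chosen so that afterwards $w \in \Z^{J + 1}$ and $\Pi(w) \in \Z$. Now
	\begin{equation}\label{eq_pw_r}
		P_w = M (R^2 - 1),
	\end{equation}
	and the assumption of Theorem \ref{thm_criterion} still holds. Since $R$ takes integer values on $\Lambda$, the polynomial (\ref{eq_pw_r}) is non-negative on $\Lambda$ exactly when $R$ has no zero there. So $L := L_w$ and $c := \Pi(w)$ have the required properties.
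\end{proof}

We need the following refinement of the theorem of Davis-Putnam-Robinson-Matiyasevich \cite{Mat}.

\begin{thm}[{Sun \cite[Theorem 1.1]{Sun}}]\label{thm_sun}
	For every recursively enumerable set $\mathcal{A} \subset \N$, there is $R \in \Z[x_0, \ldots, x_{11}]$ such that $\nu \in \N$ lies in $\mathcal{A}$ if and only if $R(\nu, \cdot)$ has a zero in $\Z^{11}$.
\end{thm}

In \cite{Sun}, this is stated with eight integer unknowns and one non-negative unknown. As explained there, the latter can be replaced by $x^2 + y^2 + z^2 + z$ with $x, y, z \in \Z$.

\begin{proof}[Proof of Theorem \ref{thm_undec}]
	Fix a recursively enumerable set $\mathcal{A}$ which is not recursive, let $R$ be as in Theorem \ref{thm_sun}, and take $X := X_d$ with $d \geq \deg R$. Suppose that the integrality of volumes on $X$ is decidable. We describe an algorithm deciding whether $\nu \in \mathcal{A}$.

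	Compute $w$, $M$ and $c = \Pi(w)$ for $R(\nu, \cdot)$, as in the previous proof. Find a rational $\epsilon > 0$ such that $w' := w + (\epsilon, 0, \ldots, 0)$ satisfies $\Pi(w') < c + 1$. Search for a zero of $R(\nu, \cdot)$ in the finite set $\{ m \in \Lambda : \epsilon s(m)^d < M \}$. If there is one, then $\nu \in \mathcal{A}$.

	Otherwise, by (\ref{eq_pw_r}), the polynomial $P_{w'} = P_w + \epsilon s^d$ is non-negative on $\Lambda$. Theorem \ref{thm_criterion} applies to $w'$ and gives $\vol(L_{w'}) = \Pi(w')$. As $F$ is nef, (\ref{eq_vol_lw}) is non-decreasing in $w_0$. Therefore
	\begin{equation}
		c \leq \vol(L_w) \leq \vol(L_{w'}) < c + 1.
	\end{equation}
	So $\vol(L_w)$ is an integer if and only if it equals $c$, that is, if and only if $\nu \notin \mathcal{A}$. Thus $\mathcal{A}$ is recursive, which is a contradiction.
\end{proof}

\section{A nowhere smooth volume function}\label{sect_rough}

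In this section, we prove Theorem \ref{thm_rough}. We first compute volumes on a blow-up of $E^2$, and then integrate them across the boundary of the big cone.

\subsection{The blow-up of the square of an elliptic curve}

Let $Y$ be the blow-up of $E^2$ at the origin, and let $Z$ be the exceptional curve. For $Q \geq 0$, we define
\begin{equation}
	G(Q) := \int_0^{\infty} \vol(Q - m Z) \, dm.
\end{equation}
By a \textit{triple} we mean three vectors $\xi_1, \xi_2, \xi_3 \in \Z^2$, any two of which form a basis. The computation below is close to that of the Seshadri constants of $E^2$ by Bauer-Schulz \cite{BS}.

\begin{lem}\label{lem_g}
	Let $Q = \sum a_i \xi_i \xi_i^T$ for a triple $(\xi_i)$ and $a_i \geq 0$. Let $e_1, e_2, e_3$ be the elementary symmetric functions of the $a_i$. Then $\vol(Q - mZ) = 0$ for $m \geq e_1$, and $G(Q) = e_1 e_2 + e_3$.
\end{lem}
\begin{proof}
	The strict transforms $C_i$ of the curves $C_{\xi_i}$ are disjoint, with $C_i^2 = -1$ and $C_i \cdot Z = 1$. For $0 \leq m \leq e_1$ and $\mu := e_1 - m$, we have $Q - mZ = P + N$, where
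	\begin{equation}
		P := \sum_i \min(a_i, \mu) \, C_i + \mu Z, \qquad N := \sum_i (a_i - \mu)_+ \, C_i.
	\end{equation}
	We have $P \cdot C_i = (\mu - a_i)_+$ and $P \cdot Z = \sum \min(a_i, \mu) - \mu \geq 0$. So the effective class $P$ is nef and orthogonal to the components of $N$, and this is the Zariski decomposition. By (\ref{eq_zariski}),
	\begin{equation}
		\vol(Q - mZ) = 2 e_2 - m^2 + \sum_i (a_i - \mu)_+^2.
	\end{equation}
	This vanishes at $m = e_1$, and by monotonicity the volume vanishes for larger $m$. Integration gives $G(Q) = 2 e_1 e_2 - \frac{1}{3} e_1^3 + \frac{1}{3} \sum a_i^3 = e_1 e_2 + e_3$.
\end{proof}

We now compare the cubic polynomials of Lemma \ref{lem_g} for adjacent triples. Writing $\xi^2$ for $\xi \xi^T$, for any basis $\xi, \xi'$ of $\Z^2$ we have
\begin{equation}\label{eq_flip}
	a \xi^2 + b \xi'^2 + c (\xi - \xi')^2 = (a + 2c) \xi^2 + (b + 2c) \xi'^2 - c (\xi + \xi')^2.
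\end{equation}
The substitution $(a, b, c) \mapsto (a + 2c, b + 2c, -c)$ adds $2c$ to $e_1$, preserves $e_2$, and adds $-2 c e_2 - 4 c^3$ to $e_3$. So in passing from the triple $(\xi, \xi', \xi - \xi')$ to the triple $(\xi, \xi', \xi + \xi')$, the cubic changes by $-4c^3$.

Recall that the \textit{Farey intervals} are obtained from $[0, 1]$, which forms the first generation, by repeatedly splitting $[p/q, p'/q']$ at $(p + p') / (q + q')$. Two of them are nested or have disjoint interiors. An interval of generation $g$ has length $1 / (q q') \leq 1 / g$.

For a Farey interval $I = [\alpha, \beta] = [p/q, p'/q']$, take $\xi = (q, p)$ and $\xi' = (q', p')$, and put $\psi_I(x) := (x - \alpha)(\beta - x)$. The coefficient $c$ of $Q = \sm{v}{u}{t}$ in (\ref{eq_flip}) is
\begin{equation}\label{eq_ci}
	c_I(Q) = \frac{t - (\alpha + \beta) u + \alpha \beta v}{|I|} = \frac{t - u^2 / v - v \, \psi_I(u / v)}{|I|},
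\end{equation}
as one checks by evaluating the middle expression on $\xi^2$, $\xi'^2$ and $(\xi - \xi')^2$.

Fix $0 < u < v$ with $u / v$ irrational, and let $t$ decrease towards $u^2 / v$. As long as $t \geq u$, the matrix $Q$ is a non-negative combination for the triple $(1, 0), (1, 1), (0, 1)$. We denote the cubic of this triple by $G_0$. After that, $Q$ crosses the walls $\{ c_I = 0 \}$, one by one, for the Farey intervals $I$ containing $u / v$. At each wall, the triple changes as in (\ref{eq_flip}). Hence for $t > u^2 / v$,
\begin{equation}\label{eq_g_sum}
	G(Q) = G_0(Q) + 4 \sum_I \big( - c_I(Q) \big)_+^3.
\end{equation}

\subsection{A series over Farey intervals}

For $x \in [0, 1]$, we define
\begin{equation}
	\Psi(x) := \sum_I \frac{\psi_I(x)_+^4}{|I|^3},
\end{equation}
where $I$ runs over all Farey intervals. The term of $I$ is supported on $I$ and bounded by $|I|^5$. So the series converges uniformly, and $\Psi$ is continuous.

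\begin{lem}\label{lem_psi}
	The function $\Psi$ is not of class $\mathscr{C}^4$ near any rational point of $]0, 1[$.
\end{lem}
\begin{proof}
	Fix $\alpha = p / q \in \, ]0, 1[$ in lowest terms. Only finitely many Farey intervals contain $\alpha$ in their interior, and their terms are polynomial near $\alpha$. Let $\Psi_1$ be the sum of the other terms. We estimate $\Psi_1(\alpha + h)$ as $h \to 0+$.

	The Farey intervals with left endpoint $\alpha$ are $[\alpha, \alpha + l_i]$, $i \geq 0$, where $l_i = 1 / (q (q' + i q))$ for some $q' \geq 1$. Their contribution is
	\begin{equation}
		h^4 \sum_i l_i \, (1 - h / l_i)_+^4.
	\end{equation}
	The sum lies between $\frac{1}{16} \sum_{l_i \geq 2h} l_i$ and $\sum_{l_i \geq h} l_i$, so it is comparable to $\log(1 / h)$.

	Any other interval which contributes to $\Psi_1(\alpha + h)$ lies in $[\alpha + l_{i + 1}, \alpha + l_i]$, for the index $i$ with $l_{i + 1} < h < l_i$. Its length is therefore $O(h^2)$. There is at most one such interval in each generation, so together they contribute $O(h^6) \sum_g g^{-2} = O(h^6)$.

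	Thus $\Psi_1(\alpha + h)$ is comparable to $h^4 \log(1 / h)$. This is incompatible with a Taylor expansion of order four at $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_rough}]
	Let $X$ be the fourfold of Example 1 attached to $Y$, $M_1 := \sm{0}{0}{1}$ and $M_2 := -Z$. The parameters of the class
	\begin{equation}
		L = L \big( \sm{v}{u}{0}, \, [t_0, t_1] \times [m_0, m_1] \big)
	\end{equation}
	are linear coordinates on the six-dimensional space $N^1(X)$. We define the open cone
	\begin{equation}
		U := \big\{ 0 < u < v < t_1, \ t_0 < 0, \ m_0 < 0, \ m_1 > 2 t_1 \big\}.
	\end{equation}

	Let $L \in U$ and $Q_t := \sm{v}{u}{t}$. If $t < u^2 / v$, then $\vol(Q_t - mZ) = 0$ for all $m$. If $m \leq 0$, then $\vol(Q_t - mZ) = \vol(Q_t)$. Lemma \ref{lem_g} applies to $Q_{t_1}$ with $e_1 = v - u + t_1 < m_1$, so by monotonicity $\vol(Q_t - mZ) = 0$ for $t \leq t_1$ and $m \geq m_1$. Hence Lemma \ref{lem_box} gives
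	\begin{equation}
		\vol(L) = 12 \int_{u^2 / v}^{t_1} \big( - 2 m_0 \det Q_t + G(Q_t) \big) dt > 0.
	\end{equation}
	In particular, $L$ is big. We substitute (\ref{eq_g_sum}) and integrate term by term, using (\ref{eq_ci}). This gives
	\begin{equation}\label{eq_vol_farey}
		\vol(L) = f(L) + 12 \, v^4 \, \Psi(u / v),
	\end{equation}
	where $f$ is a polynomial in $u, v, v^{-1}, t_1, m_0$. We derived (\ref{eq_vol_farey}) for irrational $u / v$, and by continuity it holds on all of $U$. The theorem now follows from Lemma \ref{lem_psi}.
\end{proof}

\section{Numerical Kodaira-Iitaka dimensions}\label{sect_num}

In this section, we prove Propositions \ref{prop_np} and \ref{prop_frac}.

Let $C_0$ be the nodal plane cubic $y^2 = x^2 (x + 1)$. Its smooth locus and ${\rm Pic}^0(C_0)$ are both identified with $\C^*$ by isomorphisms defined over $\Q$. Let $X$ be the blow-up of $\PP^2$ at nine distinct smooth points of $C_0$, and let $C$ be the strict transform of $C_0$. Then $C^2 = 0$, and we denote by $\tau \in \C^*$ the normal bundle of $C$.

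We use the following result, see also \cite{CFSTZ} for a recent classification of surfaces with semipositive anticanonical bundle.

\begin{thm}[Koike \cite{Koi}]\label{thm_koike}
	If $|\tau| \neq 1$, then the current of integration along $C$ has minimal singularities in its class. If $|\tau| = 1$ and $- \log |\tau^k - 1| = O(\log k)$ as $k \to \infty$, then $\mathscr{O}(C)$ has a smooth metric with semipositive curvature.
\end{thm}

\begin{proof}[Proof of Proposition \ref{prop_np}]
	The irreducible polynomial $x^4 - x^3 - x^2 - x + 1$ has a root $\tau$ on the unit circle and a real root $\tau' > 1$. Choose $\sigma$ with $\sigma(\tau) = \tau'$. Choose nine algebraic points for which the normal bundle of $C$ is $\tau$, and let $L := \mathscr{O}(C)$.

	Since $\tau$ is algebraic and is not a root of unity, Baker's theorem \cite[Theorem 3.1]{Bak} gives $- \log |\tau^k - 1| = O(\log k)$. By Theorem \ref{thm_koike}, we can take $T_{\min}$ smooth. As $L \cdot [\omega] > 0$ and $L^2 = 0$, we get $\kappa_{\rm np}(L) = 1$.

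	The conjugate surface is the blow-up along the same cubic at the conjugate points, and the normal bundle is now $\tau'$. By Theorem \ref{thm_koike}, we can take $T_{\min} = [C^{\sigma}]$. Non-pluripolar products put no mass on curves, so $\kappa_{\rm np}(L^{\sigma}) = 0$.
\end{proof}

\begin{rem}
	The pairs $(X, L)$ and $(X^{\sigma}, L^{\sigma})$ are isomorphic as abstract schemes with line bundles. So they cannot be distinguished by dimensions of coherent cohomology groups, by intersection numbers, or by orders of vanishing on birational models.
\end{rem}

\begin{proof}[Proof of Proposition \ref{prop_frac}]
	We apply Example 1 with $Y := E^2$ and $M_1 := \sm{0}{1}{0}$. We put $L := L(M_0, [-1, 1])$, where $M_0 := \mathscr{O}(C_{(1, 0)})$ has class $\sm{1}{0}{0}$. By (\ref{eq_weights}), $L$ is effective.

	Any ample line bundle on $X$ has the form $A = \pi^* A_0 + w H_1$ with $w > 0$. Here $A_0 = \sm{a}{b}{c}$ is ample, being the restriction of $A$ to a section of $\pi$, so $c > 0$. As in (\ref{eq_weights}), $h^0(X, kL + A)$ is the sum, over $-k \leq j \leq k + w$, of the dimensions $h^0$ of line bundles on $E^2$ with classes $\sm{k + a}{j + b}{c}$.

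	By the Riemann-Roch theorem and Kodaira vanishing, such a term equals $c (k + a) - (j + b)^2$ when this number is positive. It vanishes when this number is negative. For the at most two remaining values of $j$, the class is $g \, \xi \xi^T$ with $\xi$ primitive and $1 \leq g \leq c$, and the term is at most $c$. Hence
	\begin{equation}
		h^0(X, kL + A) = \sum_{j = -k}^{k + w} \big( c (k + a) - (j + b)^2 \big)_+ + O(1) \sim \frac{4}{3} (ck)^{3/2}. \qedhere
	\end{equation}
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{And} Y. Andr\'e. Pour une th\'eorie inconditionnelle des motifs. \textit{Publ. Math. IH\'ES}, 83, 1996.

\bibitem{Bak} A. Baker. \textit{Transcendental number theory}. Cambridge University Press, 1975.

\bibitem{BKS} T. Bauer, A. K\"uronya, and T. Szemberg. Zariski chambers, volumes, and stable base loci. \textit{J. Reine Angew. Math.}, 576, 2004.

\bibitem{BS} T. Bauer and C. Schulz. Seshadri constants on the self-product of an elliptic curve. \textit{J. Algebra}, 320, 2008.

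\bibitem{BN} A. Ben-Tal and A. Nemirovski. \textit{Lectures on modern convex optimization}. SIAM, 2001.

\bibitem{BoN} C. Borntr\"ager and M. Nickel. Algebraic volumes of divisors. \textit{Eur. J. Math.}, 5, 2019.

\bibitem{Bou} S. Boucksom. On the volume of a line bundle. \textit{Internat. J. Math.}, 13, 2002.

\bibitem{BFJ} S. Boucksom, C. Favre, and M. Jonsson. Differentiability of volumes of divisors and a problem of Teissier. \textit{J. Algebraic Geom.}, 18, 2009.

\bibitem{CFSTZ} Y. Chen, S. Filip, S. Sun, V. Tosatti, and J. Zhang. Compact K\"ahler surfaces with semipositive anticanonical bundle. arXiv:2609.26716.

\bibitem{Cut} S. D. Cutkosky. Zariski decomposition of divisors on algebraic varieties. \textit{Duke Math. J.}, 53, 1986.

\bibitem{ELMNP} L. Ein, R. Lazarsfeld, M. Musta\c{t}\u{a}, M. Nakamaye, and M. Popa. Asymptotic invariants of line bundles. \textit{Pure Appl. Math. Q.}, 1, 2005.

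\bibitem{FLT} S. Filip, J. Lesieutre, and V. Tosatti. The volume of a divisor and cusp excursions of geodesics in hyperbolic manifolds. arXiv:2312.01012.

\bibitem{Fin} S. Finski. Kodaira-Iitaka dimension and multiplicity: an analytic perspective. arXiv:2603.22194.

\bibitem{Hil} D. Hilbert. Beweis f\"ur die Darstellbarkeit der ganzen Zahlen durch eine feste Anzahl $n$-ter Potenzen. \textit{Math. Ann.}, 67, 1909.

\bibitem{Huy} D. Huybrechts. \textit{Lectures on K3 surfaces}. Cambridge University Press, 2016.

\bibitem{KK} K. Kaveh and A. G. Khovanskii. Newton-Okounkov bodies, semigroups of integral points, graded algebras and intersection theory. \textit{Ann. of Math.}, 176, 2012.

\bibitem{Koi} T. Koike. Ueda theory for compact curves with nodes. \textit{Indiana Univ. Math. J.}, 66, 2017.

\bibitem{KZ} M. Kontsevich and D. Zagier. Periods. In \textit{Mathematics unlimited -- 2001 and beyond}. Springer, 2001.

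\bibitem{KLM} A. K\"uronya, V. Lozovanu, and C. Maclean. Volume functions of linear series. \textit{Math. Ann.}, 356, 2013.

\bibitem{Laz} R. Lazarsfeld. \textit{Positivity in algebraic geometry I}. Springer, 2004.

\bibitem{LM} R. Lazarsfeld and M. Musta\c{t}\u{a}. Convex bodies associated to linear series. \textit{Ann. Sci. \'Ec. Norm. Sup\'er.}, 42, 2009.

\bibitem{Leh} B. Lehmann. Comparing numerical dimensions. \textit{Algebra Number Theory}, 7, 2013.

\bibitem{Les} J. Lesieutre. Notions of numerical Iitaka dimension do not coincide. \textit{J. Algebraic Geom.}, 31, 2022.

\bibitem{Mat} Yu. V. Matiyasevich. \textit{Hilbert's tenth problem}. MIT Press, 1993.

\bibitem{MP} D. Maulik and B. Poonen. N\'eron-Severi groups under specialization. \textit{Duke Math. J.}, 161, 2012.

\bibitem{Mor} D. R. Morrison. On K3 surfaces with large Picard number. \textit{Invent. Math.}, 75, 1984.

\bibitem{Nak} N. Nakayama. \textit{Zariski-decomposition and abundance}. MSJ Memoirs 14, 2004.

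\bibitem{Sun} Z.-W. Sun. Further results on Hilbert's tenth problem. \textit{Sci. China Math.}, 64, 2021.

\end{thebibliography}

\end{document}
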